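\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Halperin and Jain Hamiltonians on a cylinder]{The spectral gap of the Halperin and Jain Hamiltonians on a cylinder of arbitrary circumference}
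\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{fractional quantum Hall effect, parent Hamiltonians, spectral gap, composite fermions}
\subjclass[2020]{81V70, 81Q10, 82B10}

\begin{abstract}
We study the two-body parent Hamiltonians of the $n$-component Halperin states $(m+1,\dots,m+1,m)$ and of the unprojected Jain states, both at filling $n/(mn+1)$, on an infinite cylinder. For all $m$ and $n$, and for every circumference, we prove that there is a spectral gap above the zero modes which is uniform in the number of particles. The interaction is not truncated. The proof rests on explicit operators which cut a zero mode in two and glue the pieces back together. They are bounded and quasi-local because the filling is less than $1/m$.
\end{abstract}
\maketitle

\section{Introduction}\label{se1}

Let $V$ be a Hilbert space of finite dimension $n$, let $U$ be a unipotent operator on $V$, and let $\kappa>0$. We denote by $\fh$ the space of $V$-valued holomorphic functions $f(z)=\sum_{j\in\Z}f_jz^j$ on $\C\setminus\{0\}$ with
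$$\|f\|^2=\sum_{j\in\Z}e^{\kappa^2j^2}|U^jf_j|^2<\infty.$$
For an integer $m\geq1$, let $P$ be the orthogonal projection in $\fh\otimes\fh$ whose kernel consists of the functions divisible by $(z_1-z_2)^m$. We consider the Hamiltonian
\begin{equation}\label{1.1}
H=\sum_{1\leq i<l\leq N}P_{i,l},
\end{equation}
acting on $N$ bosons if $m$ is odd and on $N$ fermions if $m$ is even. Its {\em zero modes} are the vectors of the form
\begin{equation}\label{1.2}
\Delta^mF,\qquad\text{where }\Delta=\prod_{i<l}(z_l-z_i)\text{ and $F$ is holomorphic and antisymmetric.}
\end{equation}

Two families of fractional quantum Hall models have this form. Take a cylinder of circumference $2\pi/\kappa$ in a unit magnetic field, with axial coordinate $\xi$ and periodic coordinate $\eta$, and put $z=e^{\kappa(\xi+i\eta)}$. If $U=1$, then $\fh$ is the lowest Landau level for particles with $n$ internal states. In this case \eqref{1.1} is the pseudopotential Hamiltonian \cite{Hd} of the Halperin state $(m+1,\dots,m+1,m)$ \cite{Hp}. The best known examples are the spin singlets $(2,2,1)$ and $(3,3,2)$. If instead $V$ consists of the polynomials $p(\xi)$ of degree less than $n$ in $L^2(e^{-\xi^2}d\xi)$ and $(Up)(\xi)=p(\xi+\kappa)$, then $\fh$ is the sum of the $n$ lowest Landau levels, regarded as degenerate. Now \eqref{1.1} is the cylinder version of the parent Hamiltonian \cite{BONS,RM} of the unprojected Jain state \cite{Ja}. For $m=2$ this gives the fillings $2/5,3/7,4/9,\dots$

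The incompressibility of these states is expressed by the expectation that the positive spectrum of $H$ stays away from zero as $N\to\infty$. For a single component ($n=1$) much is now known. Nachtergaele, Warzel and Young \cite{NWY} proved a gap for a truncation of the Laughlin interaction at filling $1/3$, and the full interaction was treated on thin tori in \cite{LNSWY}. The gap at filling $1/3$ on large spheres was established in \cite{OA} and by Scheer and Khalaf \cite{SK}, and the constant was improved by Gao \cite{Ga}. Seidel and Tang \cite{ST} proved a gap for the bosonic Moore--Read Hamiltonian. They also report proofs for the Laughlin Hamiltonians at fillings $1/2$ and $1/3$ on the plane and on infinite cylinders of every circumference, which is the result closest to ours. The arguments in \cite{Ga,OA,SK,ST} compare $H^2$ with a sum of squares found for one model at a time. For $n\geq2$ there is numerical evidence \cite{FU} and an analysis of the thin cylinder limit \cite{SY}, but we know of no lower bound uniform in $N$ for the untruncated interaction, in any geometry.

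Here we prove such a bound on the cylinder for all $m$, $n$ and $\kappa$, and thus for all the Halperin and Jain Hamiltonians above (Theorem~\ref{th5.2}). The constant depends on the circumference, so the problem in the plane remains open. The main step is to split the Laurent modes of the function $F$ in \eqref{1.2} into a left and a right half, and to show that this is a bounded, quasi-local operation on the space of all zero modes. For the Laughlin wave function itself, a factorization at cut points appears in \cite{DGIL} and underlies the renewal theory of \cite{Jn,JLS}. Our estimates use the Pauli principle for $F$ and require no small parameter.

Section~\ref{se2} introduces a family of deformed norms and two preliminary estimates. The cutting and gluing operators are constructed in Section~\ref{se3}. In Section~\ref{se4} they are used to bound the distance to the zero modes by a sum of local terms. Section~\ref{se5} compares these terms with $H$ and contains the main theorem.

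\section{Weights and zero modes}\label{se2}

We fix $m,V,U,\kappa$ and set
$$\tau=\kappa^2,\qquad b=m+\frac1{2n},\qquad\theta=\frac mb,\qquad\lambda=\frac{1+\theta}2,$$
so that $\theta<\lambda<1$. The positive constants $c,C$ depend only on these data unless we say otherwise.

From now on we identify $\fh$ with $\ell^2(\Z;V)$ and call the integers {\em sites}. Let $\cF$ be the Fock space over $\fh$, bosonic for odd $m$ and fermionic for even $m$. An $N$-particle vector is a family $\Psi_j\in V^{\otimes N}$ indexed by {\em configurations} $j\in\Z^N$. A {\em mode} $\alpha$ consists of a site $j(\alpha)$ and a vector from a fixed orthonormal basis of $V$. We write $a_\alpha$ for its annihilation operator and $\cN_\alpha=a_\alpha^*a_\alpha$. The second quantization of a one-particle operator $a$ is denoted by $\Gamma(a)$. The Fock space over a direct sum is identified with a tensor product in the usual way (graded for fermions). Number-conserving operators on different factors commute.

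\begin{Definition}\label{de2.1}
A {\em weight} is a function $\phi\in C^2(\R)$ with $\lambda\tau\leq\phi''\leq\tau$. The {\em function of} a vector $\Psi$ with respect to $\phi$ is
\begin{equation}\label{2.1}
\sum_{j\in\Z^N}e^{-\phi(j)}U^{-j}\Psi_j\,z^j,\qquad\text{where }\phi(j)=\sum_i\phi(j_i),\quad U^j=\bigotimes_iU^{j_i}.
\end{equation}
Using these functions, we define $P^\phi$ and $H^\phi$ as in \eqref{1.1}. We denote by $Z^\phi\subset\cF$ the kernel of $H^\phi$ and by $\Pi^\phi$ the orthogonal projection onto it.
\end{Definition}

Thus $Z^\phi$ consists of the vectors whose functions are divisible by $\Delta^m$, and $H=H^{\phi_0}$ for $\phi_0(t)=\tau t^2/2$. Adding an affine function to $\phi$ does not change $Z^\phi$. The shift by one site maps $Z^\phi$ onto $Z^{\phi(\cdot-1)}$. In particular, a statement about the site $0$ which holds for all weights holds at every site.

We begin with a fixed number of particles.

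\begin{Proposition}\label{pr2.2}
For each $N$ there is $c_N>0$ such that $H^\phi\geq c_N(1-\Pi^\phi)$ on the $N$-particle space, for every weight $\phi$.
\end{Proposition}

\begin{proof}
In this proof constants may depend on $N$. We work in $\fh^{\otimes N}$, which suffices because the projection onto the multiples of $\Delta^m$ commutes with permutations.

We use two facts about one variable. Let $|\cdot|_t$, $t\in\Z$, be norms on a finite-dimensional space such that $|v|_t\leq Ce^{-|t'-t|}|v|_{t'}$ whenever $t$ lies between $0$ and $t'$. For $h=\sum h_tw^t$ holomorphic on $\C\setminus\{0\}$, put $\|h\|^2=\sum|h_t|_t^2$.
\begin{enumerate}
\item[(a)] The distance from $h$ to the multiples of $1-w$ is comparable to $|h(1)|_0$. Indeed, $|h(1)|_0\leq C\|h\|$, and $h-h(1)$ is such a multiple.
\item[(b)] If $h=(1-w)g$, then $\|h\|^2\asymp\sum_t\max(|g_t|_t,|g_t|_{t+1})^2$. One direction is clear. For the other, apply Young's inequality to $g_t=\sum_{t'\leq t}h_{t'}$ for $t<0$ and to $g_t=-\sum_{t'>t}h_{t'}$ for $t\geq0$.
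\end{enumerate}

For a divisor $G$ of $\Delta^m$ and $F=\sum F_\mu z^\mu$, set
$$\|F\|_G^2=\sum_\mu w_G(\mu)^2|U^\mu F_\mu|^2,\qquad w_G(\mu)=e^{\phi(\mu)}\prod e^{\max(\phi'(\mu_i),\phi'(\mu_l))},$$
where the product runs over the factors $z_i-z_l$ of $G$, with multiplicity. For $G=1$ this is the given norm. Raising $\mu_i$ by one multiplies the norm of a coefficient by a quantity comparable to $e^{\phi'(\mu_i)}$. Hence a step along a lattice line of direction $e_i-e_l$ changes its logarithm by $\phi'(\mu_i)-\phi'(\mu_l)+O(1)$. Since $\phi''\geq\lambda\tau$, facts (a) and (b) apply on each such line, with the origin at the point where $\mu_l-\mu_i\in\{0,1\}$.

Let $f=z_i-z_l$. By (b), $\|fF\|_G\asymp\|F\|_{fG}$. By (a), the $\|\cdot\|_G$-distance from $F$ to the multiples of $f$ is comparable to $\|F|_{f=0}\|_G$, where each coefficient of the restriction is measured at the origin of its line. The argument for (b) also applies on the hyperplane $f=0$ to each of the other factors of $\Delta$. There the merged variable has an exponent $p$, and $p/2$ takes the place of $\mu_i$ and $\mu_l$.

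Now let $\Psi=f^aGF$, with $0\leq a<m$ and $G$ prime to $f$. Writing $(G)$ for the multiples of $G$, we obtain
$$\dist\big(\Psi,(f^{a+1}G)\big)\asymp\|F|_{f=0}\|_{f^aG}\asymp\|(GF)|_{f=0}\|_{f^a}\asymp\dist\big(\Psi,(f^{a+1})\big)\leq\|P^\phi_{i,l}\Psi\|.$$
Starting from an arbitrary $\Psi$, we impose the factors of $\Delta^m$ one at a time. By induction, each correction has norm at most $C\sum_{i<l}\|P^\phi_{i,l}\Psi\|$.
\end{proof}

Next we take $\phi=\phi_0$. Among two-particle vectors with $j_1+j_2=p$, the kernel of $P$ is given by the equations
$$\sum_{j_1+j_2=p}(j_1-j_2)^ae^{-\tau(j_1-j_2)^2/4}\,\big(U^{\lfloor p/2\rfloor-j_1}\otimes U^{\lfloor p/2\rfloor-j_2}\big)\Psi_{j_1,j_2}=0,\qquad0\leq a<m.$$
Up to a shift, they depend only on the parity of $p$. Orthonormalizing them, we can write
$$H=\sum_{p\in\Z}\sum_\nu A_{p,\nu}^*A_{p,\nu}.$$
Here $\nu$ takes at most $mn^2$ values, and $A_{p,\nu}$ is a linear combination of products $a_\alpha a_{\alpha'}$ with $j(\alpha)+j(\alpha')=p$. Its coefficients are $O(e^{-c(j(\alpha)-p/2)^2})$. For a vector with finitely many particles, define
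\begin{equation}\label{2.2}
u_k(\Psi)=\sum_{p,\nu,\alpha}e^{-|j(\alpha)-p/2|}\big\langle A_{p,\nu}\Psi,(1+\cN_\alpha)^kA_{p,\nu}\Psi\big\rangle.
\end{equation}

\begin{Proposition}\label{pr2.3}
For even $k\geq0$ we have $u_k(\Psi)\leq C_k\langle\Psi,H(1+H)^k\Psi\rangle$.
\end{Proposition}

\begin{proof}
This is clear for $k=0$ and for fermions, so we consider bosons. First we show that
\begin{equation}\label{2.3}
\cN_\alpha^2\leq C(1+H).
\end{equation}
We may assume $j(\alpha)=0$. Let $\pi_t$ be the orthogonal projection in $\fh$ whose kernel consists of the functions vanishing at $z=e^{it}$, and let $\cN(t)$ count the particles in its range. Since $\pi_t\otimes\pi_t\leq P$, we have $\cN(t)(\cN(t)-1)\leq2H$, so $\cN(t)^2\leq1+4H$. The mean of $\pi_t$ over $t$ is block diagonal with respect to the sites, and its block at $0$ is positive definite. Hence the mean of $\cN(t)$ commutes with the number of particles at $0$ and dominates a positive multiple of it. The square of the mean is at most the mean of the square, and \eqref{2.3} follows.

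Let $O=a_\alpha^kA_{p,\nu}$. By \eqref{2.3},
\begin{equation}\label{2.4}
c\|\cN_\alpha O\Psi\|^2\leq\|O\Psi\|^2+|\langle O\Psi,OH\Psi\rangle|+|\langle O\Psi,[H,O]\Psi\rangle|.
\end{equation}
We have
$$[H,O]=[H,a_\alpha^k]A_{p,\nu}+a_\alpha^k\sum_{p',\nu'}[A^*_{p',\nu'},A_{p,\nu}]A_{p',\nu'}.$$
Each monomial here contains at most one creation operator. We move it to the other side of the inner product. The last term of \eqref{2.4} then becomes a combination of the expressions
$$\langle a_{\alpha_1}\cdots a_{\alpha_r}A_{p,\nu}\Psi,\;a_{\alpha'_1}\cdots a_{\alpha'_r}A_{p',\nu'}\Psi\rangle,\qquad r\leq k+1.$$
Their coefficients have Gaussian decay in $p'-p$, and in the distance of each mode from one of the points $j(\alpha)$, $p/2$. Moreover, for $r\geq1$,
$$\|a_{\alpha_1}\cdots a_{\alpha_r}\Phi\|^2\leq\sum_i\langle\Phi,(1+\cN_{\alpha_i})^{k+1}\Phi\rangle.$$
We multiply \eqref{2.4} by $e^{-|j(\alpha)-p/2|}$, sum over $p,\nu,\alpha$, and use the Cauchy--Schwarz inequality. This gives
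$$u_{k+2}(\Psi)\leq C_k\big(u_{k+1}(\Psi)+u_k(H\Psi)\big).$$
All these quantities are finite and $u_{k+1}^2\leq u_ku_{k+2}$. Therefore $u_{k+2}(\Psi)\leq C_k(u_k(\Psi)+u_k(H\Psi))$, and we conclude by induction.
\end{proof}

\section{Cutting and gluing operators}\label{se3}

Write $\cF=\cF_-\otimes\cF_+$, where the factors correspond to the negative and the nonnegative sites. Let $Z_-^\phi$ and $Z_+^\phi$ be the spaces of zero modes supported on the sites $j\leq-m-1$ and $j\geq0$, respectively, and put
$$Y^\phi=Z_-^\phi\otimes Z_+^\phi.$$
The homogeneous elements of $Z_\pm^\phi$ are Laurent polynomials, so Laurent polynomials are dense in $Y^\phi$.

For $L\subset\{1,\dots,N\}$ with $|L|=r$, define
$$\omega_L=\prod_{i\in L,\;l\notin L}\Big(1-\frac{z_i}{z_l}\Big),\qquad J_L=\frac{\Delta^m}{\omega_L^m}=\pm\Delta_L^m\,\Delta_{L^c}^m\prod_{l\notin L}z_l^{mr},$$
where $\Delta_L$ is the Vandermonde product in the variables from $L$. Let $\chi_L$ be the operation on Laurent series which keeps the monomials $z^\mu$ with $\mu_i<-mr$ for $i\in L$ and $\mu_l\geq-mr$ for $l\notin L$. Comparing the extreme degrees in each variable, we see that $Y^\phi$ consists of the vectors with functions
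\begin{equation}\label{3.1}
\sum_LJ_LF_L,\qquad F_L=\chi_LF_L.
\end{equation}
Each $F_L$ is antisymmetric within $L$ and within $L^c$. The {\em gluing operator} $E$ and the {\em cutting operator} $R$ are defined on functions by
\begin{equation}\label{3.2}
E\Big(\sum_LJ_LF_L\Big)=\Delta^m\sum_LF_L,\qquad R(\Delta^mF)=\sum_LJ_L\,\chi_LF.
\end{equation}
The first is a shuffle product: it multiplies the term indexed by $L$ by $\omega_L^m$.

To estimate these operators we use the centered coordinates $x_i=j_i+(m+1)/2$. A particle is on the {\em left} if $x_i<0$ and on the {\em right} if $x_i>0$. We call a configuration {\em $a$-sparse} if $|x_i|\geq(m+1)/2$ for all $i$, and
\begin{equation}\label{3.3}
\sum_{i\in B}|x_i|\geq\frac a2|B|^2\qquad\text{for every set $B$ of particles on one side.}
\end{equation}
This property is preserved when particles are deleted.

\begin{Lemma}\label{le3.1}
Every monomial of a term $J_LF_L$ in \eqref{3.1} is $(m+1/n)$-sparse, and its set of left particles is $L$.
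\end{Lemma}

\begin{proof}
By antisymmetry, at most $n$ exponents in a monomial of $F_L$ can coincide. If $B\subset L$ has $k$ elements, the degree of $J_L$ in the corresponding variables is $m\binom k2+mk(r-k)$. Hence
$$\sum_{i\in B}j_i\leq m\binom k2+mk(r-k)-\sum_{t=1}^k\big(mr+\lceil t/n\rceil\big).$$
This means that
$$-\sum_{i\in B}x_i\geq\frac m2k^2+\sum_{t=1}^k\Big(\lceil t/n\rceil-\frac12\Big)\geq\frac12\Big(m+\frac1n\Big)k^2.$$
For $k=1$ the middle expression is $(m+1)/2$. For $B\subset L^c$, the lowest degrees give the same bounds for $\sum_{i\in B}x_i$.
\end{proof}

From now on {\em sparse} means $b$-sparse, and $\sS$ is the projection onto the sparse configurations. For a sparse configuration we have, on each side and for $t\geq0$,
\begin{equation}\label{3.4}
\#\{l:|x_l|\leq t\}\leq2t,\qquad\sum_l(t-|x_l|)_+\leq\frac{t^2}{2b}.
\end{equation}
Also $\sum_{i\in B}|x_i|\geq|B|^2/4$ for an arbitrary set $B$ of particles.

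By a {\em kernel} we mean a permutation invariant scalar function $k(j,j')$ of two configurations, which vanishes unless they have the same number of particles and the same sum. It acts on Laurent coefficients. By \eqref{2.1}, for each weight it gives an operator with the matrix entries
\begin{equation}\label{3.5}
k(j,j')\,e^{\phi(j)-\phi(j')}U^{j-j'}.
\end{equation}
We use one letter for the kernel and the operator, and add the superscript $\phi$ when needed.

\begin{Proposition}\label{pr3.2}
There are kernels $E^{(s)},R^{(s)}$, $s=0,1,2,\dots$, such that for every weight the corresponding operators act only on the sites $|x|\leq2s$, have norm at most $Ce^{-cs}$, and satisfy
$$E=\sum_sE^{(s)}\quad\text{on }Y^\phi,\qquad R=\sS\sum_sR^{(s)}\quad\text{on }Z^\phi.$$
In particular, $E:Y^\phi\to Z^\phi$ and $R:Z^\phi\to Y^\phi$ are bounded uniformly in $N$ and $\phi$.
\end{Proposition}

\begin{proof}
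We regard $\phi$ as a function of $x$. Affine terms cancel in \eqref{3.5}, so we may assume $\phi(0)=\phi'(0)=0$. Throughout, $j$ is a sparse configuration, $L$ is its set of left particles, $r=|L|$, and $j'$ is another configuration, with centered coordinates $x'$. Given a set $T$ of particles, we define the {\em size} of $(j,j',T)$ by
\begin{equation}\label{3.6}
s=\sum_{i\in B}\big(|x_i|+|x'_i|\big),\qquad B=T\cup\{i:j_i\neq j'_i\}.
\end{equation}

\smallskip\noindent
{\em Step 1: the entries of $E$.} Here $T=\emptyset$. The coefficient leading from $j$ to $j'=j+\delta$ is the coefficient $c_\delta$ of $z^\delta$ in $\omega_L^m$. It does not change if we delete a particle with $\delta_i=0$.

Suppose that $c_\delta\neq0$. Then $x_i\delta_i\leq0$, and $|\delta_i|=\sum_l\nu_{il}$ for some integers $0\leq\nu_{il}=\nu_{li}\leq m$, where $l$ runs over the side opposite to $i$. We apply \eqref{3.3} to the $m$ sets $\{l:\nu_{il}\geq t\}$, $1\leq t\leq m$, whose cardinalities add up to $|\delta_i|$. This gives
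$$\sum_l\nu_{il}|x_l|\geq\frac b{2m}\,\delta_i^2.$$
Summing over $i$, we get $\frac12\sum\delta_i^2\leq\theta\mathcal A$, where $\mathcal A=\sum|x_i\delta_i|$. Therefore
$$\phi(x')-\phi(x)\leq-\lambda\tau\mathcal A+\frac\tau2\sum_i\delta_i^2\leq-(\lambda-\theta)\tau\mathcal A.$$
On the torus $|z_i|=e^{\ep x_i}$ we have $|\omega_L|\leq C_\ep$, by \eqref{3.4}. Cauchy's estimate gives $|c_\delta|\leq C_\ep e^{\ep\mathcal A}$. Since $s\leq3\mathcal A$, a small choice of $\ep$ yields
\begin{equation}\label{3.7}
|c_\delta|\,e^{\phi(x')-\phi(x)}\leq Ce^{-cs}.
\end{equation}

\smallskip\noindent
{\em Step 2: a formula for $R$.} By Lemma~\ref{le3.1}, we only need the coefficient of $z^j$ in $J_L\chi_LF$ for sparse $j$. Write $\chi_L=\prod_i(1-\chi_i')$, where $\chi'_i$ keeps the exponents of $z_i$ which $\chi_L$ discards. We expand the product as a sum over subsets $T$, and express $\chi_i'$ by Cauchy's formula. Then the required coefficient equals $\sum_{T,j'}k_T(j,j')\psi_{j'}$, where $\Delta^mF=\sum\psi_{j'}z^{j'}$ and
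\begin{equation}\label{3.8}
k_T(j,j')=(-1)^{|T\cap L|}\oint\frac{J_L(z)}{\Delta(\zeta)^m}\,z^{-j}\zeta^{j'}\prod_{i\in T}\frac{(z_i/\zeta_i)^{-mr}}{1-z_i/\zeta_i}.
\end{equation}
Here $\zeta_i=z_i$ for $i\notin T$, and $\oint$ is the mean over circles
$$|z_i|=e^{\phi'(\sigma_i)},\qquad|\zeta_i|=e^{\phi'(\rho_i)}.$$
The factors for two particles on the same side, both outside $T$, cancel. We are free to take any circles which avoid the remaining poles and satisfy $\rho_i>\sigma_i$ on $T\cap L$ and $\rho_i<\sigma_i$ on $T\setminus L$.

To choose them, put $\Sigma=\sum_{i\in T}x_i^2$ and $d=\max_{i\in T}|x_i|$, with $d=0$ if $T$ is empty. From $|T|^2/4\leq\sum_T|x_i|\leq(|T|\Sigma)^{1/2}$ we obtain
\begin{equation}\label{3.9}
|T|^3\leq16\Sigma,\qquad\sum_{i\in T}|x_i|\leq C\Sigma^{2/3},\qquad|T|\sum_{i\in T}|x_i|\leq4\Sigma.
\end{equation}
There is a subset $T'\subset T$ such that
\begin{equation}\label{3.10}
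-\frac{\lambda-\theta}2\sum_{i\in T'}x_i^2+m\sum_{\substack{i<l\\ i,l\in T'}}\min(|x_i|,|x_l|)\leq-\frac{(\lambda-\theta)^2}{32m}\,\Sigma.
\end{equation}
Indeed, select each element of $T$ independently with probability $p=(\lambda-\theta)/(8m)$. By \eqref{3.9}, the mean of the left side is at most $(-p(\lambda-\theta)/2+2mp^2)\Sigma$, which equals the right side.

Call a particle {\em near} if $|x_i|\leq2d$, and {\em far} otherwise. Let $\sigma_i=x_i$ for near particles and $\sigma_i=x_i/2$ for far ones. Thus $|\sigma_i|>d$ for far particles. Let $(\ep_i)_{i\in T}$ be an enumeration of the numbers $\frac14+\frac t{4|T|}$, $0\leq t<|T|$. We give $\rho_i$ the sign of $x_i$ and set
$$|\rho_i|=\ep_i\ \text{ on }T',\qquad|\rho_i|=|x_i|-\ep_i\ \text{ on }T\setminus T',\qquad\rho_i=\sigma_i\ \text{ off }T.$$
For a factor $\zeta_l-\zeta_i$ which does not cancel, we have $|\rho_i-\rho_l|\geq1/(4|T|)$ if $i,l\in T$, and $|\rho_i-\rho_l|\geq1/4$ otherwise. The integral \eqref{3.8} depends only on the ordering of the radii, so it does not depend on $\phi$. We make it permutation invariant by averaging over all the permitted choices of $T'$ and $(\ep_i)$.

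Let $l$ be a far particle on the left. Apart from the factor $z_l^{j'_l-j_l}$, the integrand is holomorphic in $z_l$ inside its circle. Hence $k_T(j,j')=0$ unless $j'_l\leq j_l$. If $j'_l=j_l$, we may put $z_l=0$. This produces the factor $\prod_{i\in T}(z_i/\zeta_i)^m$, and so gives \eqref{3.8} for the configuration with $l$ deleted. On the right we argue in the same way, with $z_l=\infty$. Thus far particles satisfy $x_l(x'_l-x_l)\geq0$, and those which do not move can be deleted.

\smallskip\noindent
{\em Step 3: the entries of $R$.} In \eqref{3.8}, we bound each surviving difference in terms of the larger of its two terms. A difference $z_l-z_i$ costs a factor $1+e^{-\lambda\tau|\sigma_i-\sigma_l|}$, and a difference $\zeta_l-\zeta_i$ costs a factor $(1-e^{-\lambda\tau|\rho_i-\rho_l|})^{-1}$. Each factor $(1-z_i/\zeta_i)^{-1}$ is bounded. By \eqref{3.4} and the separation of the radii, the logarithm of the total cost is at most
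\begin{equation}\label{3.11}
\mathrm{Err}=C+C\sum_{i\in T}|x_i|+C|T|^2\log(2+|T|).
\end{equation}
The three terms account for the pairs with none, one and two members in $T$. By \eqref{3.9}, $\mathrm{Err}\leq C_\ep+\ep\Sigma$ for every $\ep>0$.

After this replacement, $\log|J_L(z)\prod_iz_i^{-mr}|$ becomes $m\cM(\sigma)+m\sum_{i\in L}|\phi'(\sigma_i)|$, where
$$\cM(\sigma)=\sum_{i<l\text{ on the same side}}\max\big(|\phi'(\sigma_i)|,|\phi'(\sigma_l)|\big).$$
The same holds for $\Delta(\zeta)^m\prod_i\zeta_i^{-mr}$, with $\rho$ in place of $\sigma$. The difference of the two sums over $L$, and the passage from $j,j'$ to $x,x'$, contribute $O(\sum_T|x_i|)$. We absorb this in \eqref{3.11} and find
\begin{gather*}
\log|k_T(j,j')|+\phi(x)-\phi(x')\leq m\big(\cM(\sigma)-\cM(\rho)\big)+\sum_iD_i+\mathrm{Err},\\
D_i=\phi(x_i)-\phi'(\sigma_i)x_i-\phi(x'_i)+\phi'(\rho_i)x'_i.
\end{gather*}

Consider a pair on one side with $|\sigma_i|\geq|\sigma_l|$. It contributes to $\cM(\sigma)-\cM(\rho)$ only if $i\in T$, and then $l$ is near. The contribution is at most $\tau$ if $i\notin T'$. It is at most $\tau(|x_i|-|x_l|+1)$ if $i\in T'$ and $l\notin T'$, and at most $\tau|x_i|$ if $i,l\in T'$. Therefore \eqref{3.4} gives
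$$m\big(\cM(\sigma)-\cM(\rho)\big)\leq\frac{\theta\tau}2\sum_{i\in T'}x_i^2+m\tau\sum_{\substack{i<l\\ i,l\in T'}}\min(|x_i|,|x_l|)+C\sum_{i\in T}|x_i|.$$
For a near particle, Taylor's formula at $\rho_i$ gives
$$D_i\leq-\int_{\rho_i}^{x_i}t\phi''(t)\,dt-\frac{\lambda\tau}2(x'_i-\rho_i)^2.$$
The integral is nonnegative, and for $i\in T'$ it is at least $\lambda\tau(x_i^2-1)/2$. For a far particle, convexity and $x_i(x'_i-x_i)\geq0$ give $D_i\leq-\frac{\lambda\tau}2|x_i||x'_i-x_i|$. Together with \eqref{3.10}, these bounds show that
\begin{equation}\label{3.12}
\begin{split}
|k_T(j,j')|\,e^{\phi(x)-\phi(x')}&\leq C\exp\Big(-c\Big[\Sigma+\sum_{\text{near}}(x'_i-\rho_i)^2+\sum_{\text{far}}|x_i||x'_i-x_i|\Big]\Big)\\
&\leq Ce^{-cs}.
\end{split}
\end{equation}
For the last inequality, note that $\sum_{\text{near}}|x_i|\leq16d^2\leq16\Sigma$ by \eqref{3.4}, and that $|x'_i|\leq2|x_i|+(x'_i-\rho_i)^2$. A far particle which moves has $|x_i|+|x'_i|\leq3|x_i||x'_i-x_i|$.

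\smallskip\noindent
{\em Step 4: operator norms.} By Steps 1 and 2, a coefficient of size $s$ depends only on the particles in the window $|x|\leq2s$, and the other particles do not move. We define $E^{(s)}$ and $R^{(s)}$ by the coefficients of size $s$ (summed over $T$ for $R^{(s)}$) whenever the restriction of $j$ to the window is sparse. Otherwise we set them equal to zero. The two expansions then follow from Lemma~\ref{le3.1}.

For a nonzero entry, the window contains at most $8s$ particles, and the set $B$ in \eqref{3.6} has at most $2\sqrt s$ elements. If one of $j,j'$ is given, there are therefore at most $e^{C\sqrt s\log(2+s)}$ choices for the other one and for $T$. Since $U$ is unipotent, $\|U^{j-j'}\|$ satisfies a bound of the same form. The norm estimates now follow from \eqref{3.7}, \eqref{3.12} and the Schur test on $\ell^2(\Z^N;V^{\otimes N})$.
\end{proof}

We denote by $Y_y^\phi$, $E_y$, $R_y$ the objects obtained by shifting the cut by $y$ sites.

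\begin{Corollary}\label{co3.3}
\leavevmode
\begin{enumerate}
\item[{\rm(i)}] For every weight, every $\Psi\in Z^\phi$ and every mode $\alpha$, we have $\|\cN_\alpha\Psi\|\leq C\|\Psi\|$.
\item[{\rm(ii)}] For every $\ep>0$ there are a finite set of sites $W$, an integer $M$, and kernels $\tilde E_y,\tilde R_y$, $0\leq y\leq mn$, with the following properties for every weight. The operators act only on $W$, vanish when $W$ contains more than $M$ particles, and have norm at most $C$, with $C$ independent of $\ep$. For unit vectors $\Psi\in Z^\phi$ and $\Xi\in Y_y^\phi$,
$$\dist(\tilde R_y\Psi,Y_y^\phi)\leq\ep,\qquad\dist(\tilde E_y\Xi,Z^\phi)\leq\ep,\qquad\Big\|\sum_y\tilde E_y\tilde R_y\Psi-\Psi\Big\|\leq\ep.$$
\end{enumerate}
\end{Corollary}

\begin{proof}
By \eqref{3.2}, $E_yR_y$ acts on $\Delta^mF$ by keeping the monomials $z^\mu$ of $F$ for which $y$ is a value of the strictly increasing function
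$$u\longmapsto u+m\,\#\{i:\mu_i<u\},\qquad u\in\Z.$$
At most $n$ exponents coincide, so the steps of this function are at most $1+mn$. It therefore takes a value in $\{0,\dots,mn\}$. Hence, on $Z^\phi$,
\begin{equation}\label{3.13}
1=\sum_{y=0}^{mn}E_y\hat R_y,\qquad\text{where }\hat R_y=R_y\prod_{0\leq y'<y}(1-E_{y'}R_{y'}).
\end{equation}
The vector $E_y^{(s)}\hat R_y\Psi$ has norm at most $Ce^{-cs}\|\Psi\|$, and it has at most $C(1+s)$ particles at the site $0$. This proves (i).

For (ii), we approximate $E_y$ by a partial sum of its series. For $R_y$ we must also localize the projection $\sS$. Fix $s_0$. By \eqref{3.13}, up to an error $Ce^{-cs_0}$, the vector $\sum_{s\leq s_0}R_y^{(s)}\Psi$ is supported on configurations of a special kind. Each is obtained by moving at most $4s_0$ particles in a configuration which is $(m+1/n)$-sparse with respect to one of the cuts.

For such configurations, and for $B$ on one side of the cut $y$, we have
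$$\sum_{i\in B}|x_i|\geq\frac12\Big(m+\frac1n\Big)\big(|B|-4s_0-C\big)_+^2-mn|B|.$$
Since $b<m+1/n$, condition \eqref{3.3} with $a=b$ holds once $|B|$ exceeds some $k_0$ depending on $s_0$. For smaller $B$, it holds whenever $B$ contains a particle with $|x_i|\geq bk_0^2$. So on these configurations $\sS$ coincides with the projection which tests sparsity in a fixed finite window.

We have obtained uniformly bounded operators on finitely many sites, which approximate $E_y$ in norm and $R_y$ in norm on $Z^\phi$. We substitute them in $\hat R_y$. The errors remain small, because the factors $1-E_{y'}R_{y'}$ preserve $Z^\phi$. Finally, we take $W$ containing all the sites involved, and multiply by the projection onto at most $M$ particles in $W$. For large $M$ this changes nothing on $Y_y^\phi$ by \eqref{3.4}, and it changes little on $Z^\phi$ by (i).
\end{proof}

\section{Local description of the zero modes}\label{se4}

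The interaction has infinite range in the sites, so we localize with a soft partition. For a function $0<a\leq1$ on the sites, let
$$\Lambda_a:\cF\to\cF\otimes\cF$$
be the second quantization of the isometry $f\mapsto af\oplus\sqrt{1-a^2}\,f$. It keeps a particle at the site $j$ in the first factor with probability $a(j)^2$, and otherwise loses it to the second factor. Taking a Laurent coefficient in some of the variables preserves divisibility in the others. Hence
\begin{equation}\label{4.1}
\Lambda_aZ^\phi\subset Z^{\phi+\log a}\otimes\cF
\end{equation}
whenever $\phi$ and $\phi+\log a$ are weights.

We need one estimate for $\Lambda_a$, which holds for the Fock space over any set of sites. Let $\sD$ be the projection onto a family of configurations, each having at most $M_j$ particles at the site $j$. With $\Omega$ the vacuum of the second factor,
\begin{equation}\label{4.2}
\|(\sD\otimes1)\Lambda_a-\sD\otimes\Omega\|^2\leq2\sum_j(M_j+1)\big(1-a(j)^2\big).
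\end{equation}
Indeed, the component along $\Omega$ is $\sD(\Gamma(a)-1)$, whose squared norm is at most $\sum_jM_j(1-a(j)^2)$. The squared norm of the other component is the supremum, over initial configurations, of the probability that a particle is lost and the survivors belong to the family. In that event, one of the first $M_j+1$ particles at some site $j$ is lost.

Let $\ep_0=(1-\lambda)\tau/2$. For an interval $I\subset\R$, define $\beta_I>0$ by
$$\beta_I(t)^2=\sqrt{\frac{\ep_0}\pi}\int_Ie^{-\ep_0(t-t')^2}\,dt'.$$
This function is log-concave, and its product with $e^{\ep_0t^2}$ is log-convex. Thus $-\ep_0\leq(\log\beta_I)''\leq0$. We call a weight {\em regular} if $\phi''\geq\tau-\ep_0$. In that case
$$\phi_I=\phi+\log\beta_I$$
is a weight for every $I$.

Fix a regular weight and a positive integer $\ell$. We cut $\R$ at finitely many consecutive odd multiples of $\ell$. The resulting {\em cells} are two half-lines and some intervals of length $2\ell$. We attach a copy of $\cF$ to each cell.

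For a union $I$ of consecutive cells, let $\cJ_I$ be the isometry from $\cF$ to the tensor product of their copies which is induced by $f\mapsto\bigoplus_{\text{cells }I'\subset I}(\beta_{I'}/\beta_I)f$. Let $G_I$ be the projection onto $\cJ_IZ^{\phi_I}$, extended by the identity to the other cells. By \eqref{4.1},
\begin{equation}\label{4.3}
G_I\leq G_{I'}\ \text{ if }I'\subset I,\qquad[G_I,G_{I'}]=0\ \text{ if $I$ and $I'$ share no cell.}
\end{equation}

\begin{Proposition}\label{pr4.1}
There are $\ell$ and $\vartheta<1$ with the following property for every regular weight. Let $I_-,I_0,I_+$ be consecutive nonempty unions of cells, with $I_0$ a single cell, and let $I$ be their union. Then
$$\|G_{I_-\cup I_0}G_{I_0\cup I_+}-G_I\|\leq\vartheta.$$
\end{Proposition}

\begin{proof}
We may assume $I_0=[-\ell,\ell]$. Put $G_\pm=G_{I_0\cup I_\pm}$, $\phi_\pm=\phi_{I_0\cup I_\pm}$ and $a_\pm=\beta_{I_0\cup I_\pm}/\beta_I$. Comparing the Gaussian integrals over $[\ell,\infty)$ and $[\ell-2,\ell-1]$, we find
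\begin{equation}\label{4.4}
1-a_-(j)^2\leq\frac{\beta_{I_+}(j)^2}{\beta_{I_0}(j)^2}\leq Ce^{-2\ep_0(\ell-j)}\qquad\text{for }j\leq\ell-2.
\end{equation}
The mirror image holds for $a_+$. Below, $o(1)$ refers to $\ell\to\infty$, and it is uniform in the weight, in $I_\pm$ and in the number of particles.

We first prove that, for large $\ell$ and all $\Psi\in\cF$,
\begin{equation}\label{4.5}
\dist(\Psi,Z^{\phi_I})\leq C(d_-+d_+),\qquad d_\pm=\dist(\Lambda_{a_\pm}\Psi,Z^{\phi_\pm}\otimes\cF).
\end{equation}
By \eqref{4.1}, we may take $\Psi$ to be a unit vector orthogonal to $Z^{\phi_I}$. Fix $\ep>0$ and let $O$ be one of the kernels of Corollary~\ref{co3.3}(ii). It involves at most $M$ particles on the finite set $W$, and $O^{\phi_\pm}=\Gamma(a_\pm)O^{\phi_I}\Gamma(a_\pm)^{-1}$. Hence \eqref{4.2} on $W$ and \eqref{4.4} give
$$\|\Lambda_{a_\pm}O^{\phi_I}-(O^{\phi_\pm}\otimes1)\Lambda_{a_\pm}\|=o(1).$$
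Put $\Xi_y=\tilde R_y^{\phi_I}\Psi$ and $\eta=C(d_-+d_++\ep)+o(1)$. The corollary, applied with the weights $\phi_\pm$, now gives
\begin{equation}\label{4.6}
\Big\|\sum_y\tilde E^{\phi_I}_y\Xi_y-\Psi\Big\|\leq\eta,\qquad\dist(\Lambda_{a_\pm}\Xi_y,Y_y^{\phi_\pm}\otimes\cF)\leq\eta.
\end{equation}

Let $Q$ and $Q'$ be the projections onto the left factors of $Y_y^{\phi_I}$ and $Y_y^{\phi_-}$. They act on the sites $j<y$. Their ranges are supported on sparse configurations and are related by $\Gamma(a_-)$. By \eqref{3.4} and \eqref{4.4}, we have $\Gamma(a_-)=1+o(1)$ on these configurations, so $\|Q-Q'\|=o(1)$. Applying \eqref{4.2} on the sites $j<y$, with $\sD$ the projection onto the sparse configurations, we get
$$\|(Q'\otimes1)\Lambda_{a_-}\Xi_y\|=\|Q\Xi_y\|+o(1).$$
Since $\Lambda_{a_-}$ is an isometry, \eqref{4.6} implies $\|(1-Q)\Xi_y\|\leq\eta+o(1)$. The same argument with $a_+$ applies to the right factor. Thus $\dist(\Xi_y,Y_y^{\phi_I})\leq2\eta+o(1)$.

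Using the corollary with the weight $\phi_I$, and the first inequality in \eqref{4.6}, we conclude that
$$1=\dist(\Psi,Z^{\phi_I})\leq C(d_-+d_++\ep)+o(1),$$
where $C$ does not depend on $\ep$. We choose first $\ep$ and then $\ell$, and obtain \eqref{4.5}.

Now let $G^0_\pm$ and $G_I^0$ be defined like $G_\pm$ and $G_I$, with all of $\cF$ in place of the zero modes. They are the second quantizations of one-particle projections $p_\pm$ and $p$. At each site, the norm of $p_-p_+-p$ is the cosine of the angle between two planes in a three-dimensional space, namely
$$\frac{\beta_{I_-}\beta_{I_+}}{\beta_{I_-\cup I_0}\,\beta_{I_0\cup I_+}}.$$
By \eqref{4.4} and its mirror image, this is at most $1/2$ for large $\ell$. Hence $\|G^0_-G^0_+-G^0_I\|\leq1/2$, and so
$$1-G_I^0\leq2\big[(1-G_-^0)+(1-G_+^0)\big]\leq2\big[(1-G_-)+(1-G_+)\big].$$

Let $\psi$ be any vector on the cells of $I$, and put $\delta=\|(1-G_-)\psi\|+\|(1-G_+)\psi\|$. Write $G^0_I\psi=\cJ_I\Psi$. Then $\|\psi-\cJ_I\Psi\|\leq2\delta$ and $d_\pm=\|(1-G_\pm)\cJ_I\Psi\|\leq3\delta$. By \eqref{4.5}, $\|(1-G_I)\psi\|\leq C\delta$. Thus $1-G_I\leq C[(1-G_-)+(1-G_+)]$, which gives $\|G_-G_+-G_I\|\leq1-1/C$.
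\end{proof}

\begin{Proposition}\label{pr4.2}
There is an integer $\ell'$ such that the functions $\beta_k=\beta_{[\ell+k\ell',\,\ell+(k+2)\ell']}$ satisfy
\begin{equation}\label{4.7}
\dist(\Psi,Z^\phi)^2\leq2\sum_{k\in\Z}\dist\big(\Lambda_{\beta_k}\Psi,\;Z^{\phi+\log\beta_k}\otimes\cF\big)^2
\end{equation}
for every regular weight $\phi$ and every $\Psi\in\cF$.
\end{Proposition}

\begin{proof}
Number the cells, and let $G_{[p,q]}$ correspond to the cells $p,\dots,q$. For $p<t<t'<q$, the relations \eqref{4.3} give
$$G_{[p,t']}G_{[t,q]}-G_{[p,q]}=\big(G_{[p,t']}G_{[t+1,q]}-G_{[p,q]}\big)\big(G_{[p,t]}G_{[t,q]}-G_{[p,q]}\big).$$
By Proposition~\ref{pr4.1} and induction on the overlap,
\begin{equation}\label{4.8}
\|G_{[p,t']}G_{[t,q]}-G_{[p,q]}\|\leq\vartheta^{\,t'-t+1}.
\end{equation}

We finish by the method of Fannes, Nachtergaele and Werner. Choose $r$ with $\vartheta^r\leq1/4$, group the cells into blocks $B_k$ of $r$ cells, and let $h_k=1-G_{B_k\cup B_{k+1}}$. Lemma~6.3 of \cite{FNW} states that two orthogonal projections $h,h'$ satisfy
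$$hh'+h'h\geq-\|(1-h)(1-h')-G\|\,(h+h'),$$
where $G$ projects onto their common kernel. By \eqref{4.8}, $h_kh_{k+1}+h_{k+1}h_k\geq-\frac14(h_k+h_{k+1})$. All other pairs commute, so $(\sum h_k)^2\geq\frac12\sum h_k$. Repeated use of \eqref{4.8} shows that the kernel of $\sum h_k$ is the range of $G_\R$. Hence $1-G_\R\leq2\sum h_k$.

We take the expectation in $\cJ_\R\Psi$ and let the two extreme cuts go to infinity. The two terms containing a half-line tend to zero. Indeed, the probability of finding a particle in their cells tends to zero, and the vacuum is a zero mode. This gives \eqref{4.7} with $\ell'=2r\ell$.
\end{proof}

\section{The spectral gap}\label{se5}

It remains to bound the right side of \eqref{4.7} by the energy. Each term typically involves a bounded number of particles, so a polynomial lower bound for the gap will be enough. We obtain it by induction on $N$, in the manner of \cite{CCL}, using an identity which was applied to pseudopotentials in \cite{WMS}. It is noted in \cite{ST} that this induction would have no loss if \eqref{5.1} below held with $K=2$. For our purposes any $K$ will do.

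\begin{Proposition}\label{pr5.1}
There is an even integer $K$ such that, for every regular weight,
\begin{equation}\label{5.1}
\sum_\alpha\|\Pi^\phi a_\alpha\Psi\|^2\leq K\|\Psi\|^2\qquad\text{for all $N$-particle vectors }\Psi\perp Z^\phi.
\end{equation}
Consequently, $1-\Pi^\phi\leq CN^KH^\phi$ on the $N$-particle space.
\end{Proposition}

\begin{proof}
Put $\Phi_\alpha=\Pi^\phi a_\alpha\Psi$ and $\Theta=\sum_\alpha a_\alpha^*\Phi_\alpha$. Then
\begin{equation}\label{5.2}
\sum_\alpha\|\Phi_\alpha\|^2=\langle\Psi,\Theta\rangle\leq\|\Psi\|\dist(\Theta,Z^\phi).
\end{equation}
In $\Lambda_{\beta_k}a_\alpha^*\Phi_\alpha$, the new particle is created either in the first factor, with amplitude $\beta_k(j(\alpha))$, or in the second. By \eqref{4.1}, the second part lies in $Z^{\phi+\log\beta_k}\otimes\cF$. By Corollary~\ref{co3.3}(i), the first part has norm at most $C\beta_k(j(\alpha))\|\Phi_\alpha\|$. Therefore \eqref{4.7} and the Schur test give
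$$\dist(\Theta,Z^\phi)^2\leq C\sum_k\Big(\sum_\alpha\beta_k(j(\alpha))\|\Phi_\alpha\|\Big)^2\leq C\sum_\alpha\|\Phi_\alpha\|^2.$$
With \eqref{5.2}, this proves \eqref{5.1}.

For $N\geq2$, let $\gamma_N$ be the best constant in $H^\phi\geq\gamma_N(1-\Pi^\phi)$ on $N$ particles. For a unit vector $\Psi\perp Z^\phi$ we have $\sum_\alpha\|a_\alpha\Psi\|^2=N$, and so
$$(N-2)\langle\Psi,H^\phi\Psi\rangle=\sum_\alpha\langle a_\alpha\Psi,H^\phi a_\alpha\Psi\rangle\geq\gamma_{N-1}(N-K).$$
Thus $\gamma_N\geq\gamma_{N-1}(N-K)/(N-2)$ for $N>K+2$. Proposition~\ref{pr2.2} covers the remaining values of $N$, and we get $\gamma_N\geq cN^{-K}$.
\end{proof}

We can now prove the result announced in the introduction.

\begin{Theorem}\label{th5.2}
For all $m,n\geq1$, all $\kappa>0$ and every unipotent $U$, there is $\gamma>0$ such that the Hamiltonian \eqref{1.1} satisfies
$$H^2\geq\gamma H$$
for every number of particles. In particular, on a cylinder of any circumference, the parent Hamiltonians of the Halperin states $(m+1,\dots,m+1,m)$ and of the unprojected Jain states at filling $n/(mn+1)$ have a spectral gap which is uniform in $N$.
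\end{Theorem}

\begin{proof}
The weights $\phi_0$ and $\phi^{(k)}=\phi_0+\log\beta_k$ are regular. Let $\cN$ be the total number operator. By Propositions~\ref{pr4.2} and~\ref{pr5.1},
\begin{equation}\label{5.3}
\dist(\Psi,\ker H)^2\leq C\sum_k\big\langle\Lambda_{\beta_k}\Psi,\;(\cN^KH^{\phi^{(k)}}\otimes1)\,\Lambda_{\beta_k}\Psi\big\rangle.
\end{equation}
The $k$th term is the expectation in $\Psi$ of a sum over pairs of particles. Each summand acts on its pair by
$$X_k=(\beta_k\otimes\beta_k)\,P^{\phi^{(k)}}(\beta_k\otimes\beta_k).$$
On the other particles it acts by multiplication by the mean of $(2+S)^K$, where $S$ is the number of survivors among them.

The operator $X_k$ preserves $p=j_1+j_2$ and vanishes on the kernel of $P$. Since $\beta_k$ is log-concave, $\beta_k(j_1)\beta_k(j_2)\leq\beta_k(p/2)^2$. Hence $X_k\leq\beta_k(p/2)^4P$ for each $p$.

The variable $S$ is a sum of independent Bernoulli variables, with mean $\sum_\alpha\beta_k(j(\alpha))^2\cN_\alpha$. Using also Jensen's inequality, we see that the mean of $(2+S)^K$ is at most
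$$C\Big(1+\sum_\alpha\beta_k(j(\alpha))^2\cN_\alpha\Big)^K\leq C\sum_\alpha\beta_k(j(\alpha))^2(1+\cN_\alpha)^K.$$
Finally, the Gaussian decay of $\beta_k$ gives $\sum_k\beta_k(p/2)^4\beta_k(j)^2\leq Ce^{-|j-p/2|}$. The right side of \eqref{5.3} is therefore at most $Cu_K(\Psi)$. By Proposition~\ref{pr2.3},
$$1-\Pi^{\phi_0}\leq CH(1+H)^K,$$
with $C$ independent of $N$. So every positive point $e$ of the spectrum of $H$ satisfies $Ce(1+e)^K\geq1$.
\end{proof}

\begin{Remark}\label{re5.3}
The theorem does not depend on the choice of pseudopotential coefficients. Let $P'$ be a nonnegative two-body interaction which preserves $j_1+j_2$, commutes with the shift of the sites, and has the same kernel as $P$. For each $p$, the orthogonal complement of this kernel is finite-dimensional, and up to a shift there are only two values of $p$. Hence $P'\geq cP$, and $\sum P'_{i,l}$ is uniformly gapped as well. For example, this covers two-component bosons with arbitrary positive intraspecies and interspecies contact couplings.
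\end{Remark}

\begin{Remark}\label{re5.4}
The essential hypothesis is that the filling $n/(mn+1)$ is less than $1/m$. It enters through Lemma~\ref{le3.1}, and it supplies the inequality $\theta<1$ used in \eqref{3.7} and \eqref{3.10}. Our bound is not uniform in $n$ or in the circumference, and we make no claim about the plane, the sphere or the torus. Sections~\ref{se4} and~\ref{se5} use the form \eqref{1.2} of the zero modes only through Section~\ref{se2} and Corollary~\ref{co3.3}. A natural next question is whether cutting and gluing operators exist for the Read--Rezayi states, whose zero modes are not the multiples of a single polynomial.
\end{Remark}

\end{document}
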